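\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{P}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\df}{\mathrm{def}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Non-Power Words are Almost Uniform on Classical Groups of Large Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
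Let $w$ be an element of a free group which is not a proper power. We prove that the value of $w$ at a random tuple in a finite classical group of dimension $n$ over $\F_q$ is within $O_w(n^{-1/6})$ of the uniform distribution in the $L^1$ norm, uniformly in $q$ and in the type of the group. We also show that $w$ is almost uniform for the family of all finite simple groups of Lie type whose rank exceeds a bound depending only on $w$. The proof is an entropy argument, by induction on the dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be the free group on $x_1,\ldots,x_d$ and $G$ a finite group with uniform measure $U_G$. Substituting independent uniform elements of $G$ into a word $w\in F$ produces a probability measure $w_*U_{G^d}$ on $G$. The word is called \emph{almost uniform} for a family of groups if the $L^1$ distance $\Vert w_*U_{G^d}-U_G\Vert$ tends to $0$ as $|G|\to\infty$ within the family.

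Shalev \cite[Problem~4.7]{Sha} and Larsen \cite[Question~3.1]{L1} asked whether every word which is not a proper power is almost uniform for the finite simple groups. This is known for the commutator \cite{GS}, for $x_1^ax_2^b$ and for certain words in which each letter occurs twice \cite{LS}, and for products of two non-trivial words in disjoint variables \cite{LST}. Larsen \cite{L2} proved it for a set of words of density one when the root system and the characteristic are fixed. His method rests on the Lang--Weil estimates and gives nothing when the rank grows. For a general word in large rank, one has upper bounds for the fibers (see \cite{LST}), and information on special statistics such as the number of fixed vectors \cite{EJ,EPS}.

We answer the question for groups of Lie type of large rank, for every word and over every finite field.

\begin{thm}
\label{main}
Let $w\in F$ be non-trivial and not a proper power. There exists $C(w)$ such that if $G$ is $\SL_n(q)$, $\SU_n(q)$, $\Sp_n(q)$, $\Omega^\pm_n(q)$, or $\Omega_n(q)$ with $nq$ odd, then
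$$\Vert w_*U_{G^d}-U_G\Vert\le C(w)\,n^{-1/6}.$$
\end{thm}

The bound passes to the simple quotients. The same method handles a fixed large rank as $q\to\infty$.

\begin{thm}
\label{family}
For such a word $w$ there exists $r(w)$ such that $w$ is almost uniform for the family of all finite simple groups of Lie type of rank at least $r(w)$.
\end{thm}

The hypothesis on $w$ is necessary. Indeed, let $m\ge2$ and let $q\equiv1\pmod m$ be large. A proportion bounded away from $0$ of the elements of $\SL_n(q)$ have two simple eigenvalues in $\F_q$ whose ratio is not an $m$th power, and these are not $m$th powers modulo the center. We do not treat the remaining cases of the question, namely alternating groups and groups of rank less than $r(w)$.

Here is an outline of the proof. Choose a random homomorphism $F\to G$ and a random vector $p$ in the natural module. The \emph{frame} of $p$ consists of the vectors $\gamma p$, where $\gamma$ runs over the initial segments of $w$. We ask how random a frame is for an observer who knows only the value of $w$. If $w=x_1^2$, the observer nearly knows $x_1$, and the frame $(p,x_1p)$ is far from random. We show that for a non-power word, frames are as random as they can be, subject to some obvious identities between inner products. This suffices: multiplying $x_1$ by an element supported on a few vectors does not change the law of $w$, but it changes the value of $w$ by factors supported on their frames, and random factors of this kind have a mixing effect.

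To measure the randomness of frames we use entropy. The members of a frame correspond to the vertices of a cycle labelled by $w$. In \S4 we split off a hyperbolic plane, and find that one frame in dimension $n+2$ carries the same information as $d$ partial frames in dimension $n$, which correspond to the \emph{edges} of the cycle with each label. In \S5 we show that the entropy missing from these partial frames is at most $\beta<1$ times the entropy missing from a whole frame. The resulting recursion is solved in \S6, and the theorems are deduced in \S7. The chief difficulty is that the identities between inner products must be accounted for exactly, since an error of constant size at each step would be fatal.

Several ideas are borrowed. Comparing systems of consecutive sizes is the cavity scheme of Aizenman, Sims, and Starr \cite{ASS}, and conditioning on further random samples is the pinning device used with it in \cite{CEGHR}. The comparison of edges with vertices uses the stackings of Louder and Wilton \cite{LW}. Its simple form, Proposition~\ref{raw}, is a variant of Shomroni's polymatroid inequalities \cite{Sho}, which are related to Bowen's $f$-invariant \cite{Bow}. The result of \cite{Sho} that word values in $S_n$ have the expected entropy up to $O(\sqrt n\log^2n)$ is the closest in spirit to ours. Lemmas~\ref{twosource} and~\ref{hash} adapt standard arguments about randomness extraction \cite{CG,ILL}. At the last step we use the character bound of Larsen and Tiep \cite{LT}.

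\section{Classical groups and entropy}

We may assume that $w=y_L\cdots y_1$ is cyclically reduced, that it involves every generator, that $y_1=x_1$, and that $L\ge2$. The letter $x$ ranges over the generators. Positive constants $c,C,c_0,C_1,\ldots$ and implied constants depend only on $w$, and $n$ is large in terms of $w$. \emph{The function $\log$, the entropy $H$, and the mutual information $I$ are taken to base $q$.}

Let $k=\F_q$ in the symplectic and orthogonal cases, $k=\F_{q^2}$ in the unitary case, and $k=\F_q\times\F_q$, with the exchange involution, in the linear case. Then $G$ acts on a free $k$-module $V$ of rank $n$, preserving an alternating, quadratic, or Hermitian form whose associated pairing $\ip{\ }{\ }$ is non-degenerate. In the linear case, $V$ is the sum of the natural module and its dual. We write $\Tr$ for the trace from $k$ to $\F_q$.

We regard $v\in V^m$ as a map $k^m\to V$, and call $v$ \emph{independent} if this map is injective. The pull-back of the form is denoted $Q(v)$; it lies in the $\F_q$-space $\cQ_m$ of forms of the same kind on $k^m$. For two tuples, $\ip v{v'}$ is the matrix of inner products. A \emph{point} is an element of $V^2$. Put
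$$N=\log|V^2|,\qquad \tau=\log|M_2(k)|,\qquad \tau_0=\log|\cQ_2|.$$

Let $\rho\colon F\to G$ be a uniformly random homomorphism. We write $\gamma v$ for $\rho(\gamma)v$ and, inside entropies, $w$ for $\rho(w)$. Unless otherwise stated, random vectors and points are uniform and are chosen independently of each other and of $\rho$. Let $R=100L$.

\begin{lem}
\label{free}
There exists $c_0>0$ such that for $m=\lceil c_0n\rceil$ random vectors $v_i$, the tuple $(\gamma v_i)_{|\gamma|\le RL,\,i\le m}$ is independent with probability at least $1-q^{-n/2}$.
\end{lem}

\begin{proof}
Let $M=O(m)$ be the length of the tuple. Reveal its members in order of $|\gamma|$, stopping if a dependence appears. After the $v_i$ themselves, each step evaluates a letter $y$ at a vector $v$ which is independent of the vectors where $y$ is already known. Thus $yv$ is uniform on a translate of the orbit of $v$ under the stabilizer of those vectors. By Witt's theorem, or linear algebra in the case of $\SL_n$, this orbit has at least $q^{-CM}|V|$ elements (cf.\ \cite[Lemma~2.4]{LT}). At most $2q^{M-n}|V|$ vectors would create a dependence. The total probability of failure is at most $2Mq^{(C+1)M-n}$.
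\end{proof}

Call $\rho$ \emph{generic} if every non-zero element of $k[F]$ supported on words of length at most $RL$ acts on $V$ with $\F_q$-rank at least $c_0n$. Call $g\in G$ \emph{generic} if the same holds for $f(g)$ whenever $f$ is a non-zero Laurent polynomial over $k$ with exponents in $[-R,R]$. By Lemma~\ref{free}, each of $\rho$, $\rho(w)$, and a uniform element of $G$ is generic with probability at least $1-q^{-n/2}$.

\begin{lem}
\label{quadrics}
Let $t\le c_0n/4$, and let $f\colon V^m\to\F_q^t$ be given by polynomials of degree at most $2$. Suppose each non-trivial linear combination of its coordinates is a non-zero linear form or has polar form of rank at least $c_0n$. Then $f$ takes each value with probability $q^{-t}(1+O(q^{-cn}))$.

The hypothesis on linear combinations holds for the map on points
\begin{equation}
\label{gram}
p\mapsto\bigl(Q(p),\ (\ip{\gamma p}p)_{\gamma\in Z},\ \ip pz\bigr)
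\end{equation}
if $\rho$ is generic, $z$ is an independent tuple, and $Z$ is a set of words of length at most $R$ with $Z\cap Z^{-1}=\emptyset$.
\end{lem}

\begin{proof}
The mean of a non-trivial additive character of a quadratic polynomial of polar rank $r$ has absolute value at most $q^{-r/2}$. The first claim follows by Fourier inversion. For (\ref{gram}), the polar form of a linear combination is $\sum_{i,j\le2}\Tr\ip{a_{ij}p_i}{p'_j}$ with $a_{ij}\in k[F]$. The coordinates indexed by $\gamma$ contribute only to the coefficients of $\gamma^{\pm1}$, and those of $Q(p)$ only to the coefficient of $1$. So some $a_{ij}$ is non-zero, unless the combination involves only $\ip pz$.
\end{proof}

If $u$ is a tuple of $j$ points with an arbitrary law and $\cD$ is any random variable, the \emph{deficiency} of $u$ given $\cD$ is
$$\df(u\mid\cD)=jN-H(u\mid\cD).$$
It is non-negative, obeys the chain rule, and increases when $u$ or $\cD$ is enlarged. It is the expectation of $\log(q^{jN}\Pr(u\mid\cD))$, where $\Pr(u\mid\cD)$ is the conditional probability of the value which actually occurs. The negative part of this variable has expectation at most $1$, so
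\begin{equation}
\label{markov}
\Pr\bigl[\Pr(u\mid\cD)>q^{c_0n/4-jN}\bigr]=O\Bigl(\frac{1+\df(u\mid\cD)}n\Bigr).
\end{equation}

\begin{lem}
\label{twosource}
Let $\cU,\cU',\cD$ be random variables such that $\cD$ determines $\rho(w)$, and $\cU,\cU'$ determine tuples $u,u'$ of $O(1)$ points. Suppose that $t$ equations
$$\lambda_i(u,u')=f_i(\cU,\cD)+f'_i(\cU',\cD)$$
always hold, where the $\lambda_i$ are formally linearly independent $\F_q$-linear functionals of the matrices $\ip{w^ju_a}{u'_b}$, $|j|\le R$. Then
$$I(\cU;\cU'\mid\cD)\ge t-O\Bigl(\frac{1+\df(u\mid\cD)+\df(u'\mid\cD)}n\Bigr).$$
\end{lem}

\begin{proof}
Let $\Pr'$ be the law under which $\cU$ and $\cU'$ keep their conditional laws given $\cD$ but are conditionally independent. Let $\cE$ be the event that $\rho(w)$ is generic and that the inequality in brackets in (\ref{markov}) fails for both $u$ and $u'$. Under either law, the probability of the complement of $\cE$ is bounded by the error term in the statement.

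Fix a value of $\cD$ with $\rho(w)$ generic. A non-trivial combination $\lambda$ of the $\lambda_i$ is a bilinear form of rank at least $c_0n$. If $u$ and $u'$ range over spaces of cardinality $a$ and $a'$, and $\psi$ is a non-trivial character of $\F_q$, the matrix $\psi(\lambda(u,u'))$ therefore has norm at most $(aa'q^{-c_0n})^{1/2}$. On $\cE$, the conditional laws of $u$ and $u'$ have squared $\ell^2$ norms at most $q^{c_0n/4}/a$ and $q^{c_0n/4}/a'$. Hence
$$\bigl|\E'[1_{\cE}\,\psi(\lambda-f-f')]\bigr|\le q^{-c_0n/4},$$
where $f,f'$ are the corresponding combinations of the $f_i,f_i'$. So the $\Pr'$-probability that $\cE$ and all the equations hold is at most $q^{-t}+q^{-c_0n/4}$.

Define $\theta=1$ outside $\cE$. On $\cE$, let $\theta=q^t$ if the equations hold and $\theta=0$ otherwise. Since $t=O(1)$, the lemma follows from the inequality $I(\cU;\cU'\mid\cD)\ge\E\log\theta-\log\E'\theta$.
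\end{proof}

\section{Frames}

Let $X=\langle w\rangle\backslash F$ be the Schreier graph, with an $x$-edge from each $s$ to $sx$. It consists of a cycle $Y$ of length $L$ through the base vertex $\langle w\rangle$, with trees attached. Let $S$ be the set of vertices within distance $10L$ of $Y$. For $T\subset X$ put $T_x=\{s\in T: sx\in T\}$. If $T$ is finite, connected, and contains $Y$, then $\sum_x|T_x|=|T|$.

The assumption that $w$ is not a power enters only through the following lemma.

\begin{lem}
\label{stacking}
A reduced word of length at least $L$ labels at most one path in $Y$. Moreover, there is a total order on the vertices of $Y$ such that for each $x$, the map $s\mapsto sx$ is increasing on $Y_x$.
\end{lem}

\begin{proof}
Two such paths would show that $w$ equals a non-trivial rotation of itself, and so is a power, or that $w$ is conjugate to $w^{-1}$, which is impossible in $F$. Louder and Wilton \cite[\S3]{LW} prove that an immersed loop in a graph $\Gamma$ which is not a proper power lifts to an embedding in $\Gamma\times\mathbb R$. Apply this to the map from $Y$ to the bouquet of $d$ circles, and order the vertices by height.
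\end{proof}

Fix a spanning tree of $S$, and let $\gamma_s$ be the label of the tree path from the base vertex to $s$. For $T\subset S$ and a point $p$, the \emph{frame} $Tp$ is the tuple $(\gamma_sp)_{s\in T}$, and its members are called \emph{marks}. Once $\rho(w)$ is known, the information in $Tp$ does not depend on the choice of coset representatives. For a list $\mathbf T=(T_1,\ldots,T_K)$ and random points $p_1,\ldots,p_K$, define
$$A_n(\mathbf T)=\log|G|+N\sum_a|T_a|-H(w,T_1p_1,\ldots,T_Kp_K).$$
We write $T^K$ for a list of $K$ copies of $T$, and put
$$A_n(K)=A_n(S^K),\qquad a_n(K)=A_n(K+1)-A_n(K).$$
Then $a_n(K)=\df(Sp\mid w,Sp_1,\ldots,Sp_K)$ is non-negative and increasing in $K$. If $u,u'$ are disjoint families of marks belonging to at most $B$ points, then
\begin{equation}
\label{crude}
\df(u\mid w,u')\le A_n(B)-A_n(0)\le Ba_n(B).
\end{equation}

Marks satisfy some obvious identities. All marks of $p$ have the same value of $Q$. Moreover, for $T,T'\subset Y$, let
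$$\mu(\gamma;T,T')=|\{s\in T': s\gamma\in T\}|.$$
Each $s$ counted here gives an expression
\begin{equation}
\label{expression}
\ip{\gamma p}{p'}=\ip{w^j\gamma_{s\gamma}p}{\gamma_sp'}
\end{equation}
in terms of $\rho(w)$, $Tp$, and $T'p'$, and distinct pairs $(\gamma,s)$ give formally distinct expressions. Put
$$\kappa(T,T')=\sum_{\gamma\in F}(\mu(\gamma;T,T')-1)^+,\qquad
\kappa'(T)=\sum_{\gamma\ne1}(\mu(\gamma;T,T)-1)^+.$$
By Lemma~\ref{stacking}, only words of length less than $L$ contribute. For a list of non-empty subsets of $Y$, the number of identities over $\F_q$ is
$$\kappa[\mathbf T]=\tau\sum_{a<b}\kappa(T_a,T_b)+\sum_a\Bigl(\frac\tau2\kappa'(T_a)+\tau_0(|T_a|-1)\Bigr).$$
The quantity we really wish to bound is the \emph{excess}
$$D_n(\mathbf T)=A_n(\mathbf T)-\kappa[\mathbf T].$$
We write
$$\delta(T\mid\mathbf T)=D_n(\mathbf T,T)-D_n(\mathbf T),\qquad D_n(K)=D_n(Y^K),\qquad \Delta_n(K)=\delta(Y\mid Y^K).$$

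\begin{lem}
\label{count}
We have
$$\kappa[Y^{K+1}]-\kappa[Y^K,Y_{x_1},\ldots,Y_{x_d}]=K(L-1)\tau+(L-d)\tau+(d-1)\tau_0.$$
\end{lem}

\begin{proof}
Let $\kappa_j=\sum_{|\gamma|\ge j}(\mu(\gamma;Y,Y)-1)^+$. Then $\kappa(Y,Y)=\kappa_0$ and $\kappa'(Y)=\kappa_1$, while $\kappa_0-\kappa_1=L-1$ and $\kappa_1-\kappa_2=2(L-d)$.

Send a pair $(x,\gamma)$ to $\gamma$ if $\gamma$ begins with $x$, and to $x^{-1}\gamma$ otherwise. This is a bijection onto the non-trivial reduced words, and $\mu(\gamma;Y,Y_x)$ is the number of paths in $Y$ labelled by the image. Hence $\sum_x\kappa(Y,Y_x)=\kappa_1$. Extending paths in this way at both ends gives
$$\sum_{x\ne x'}\kappa(Y_x,Y_{x'})+\sum_x\kappa'(Y_x)=\kappa_2.$$
Finally, $\sum_x(|Y_x|-1)=L-d$.
\end{proof}

\begin{lem}
\label{monotone}
Let $\mathbf T'$ be obtained from $\mathbf T$ by adding at most $dL$ marks, to old or new points. Then
$$\delta(T\mid\mathbf T)\le\delta(T\mid\mathbf T')+O\Bigl(\frac{1+A_n(\mathbf T',T)-A_n(0)}n\Bigr).$$
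\end{lem}

\begin{proof}
Let $\cD$ consist of $\rho(w)$ and the marks of $\mathbf T$, and let $u'$ be the tuple of added marks. Then
$$\delta(T\mid\mathbf T')-\delta(T\mid\mathbf T)=I(Tp;u'\mid\cD)-t,\qquad t=\tau\sum_b\bigl(\kappa(T,T'_b)-\kappa(T,T_b)\bigr).$$
For each $b$ and $\gamma$, choose one of the expressions (\ref{expression}) for $\ip{\gamma p}{p_b}$, avoiding the added marks if possible. Equate it to each of the other expressions which involve an added mark. This gives $t$ formally independent equations over $\F_q$, and Lemma~\ref{twosource} applies.
\end{proof}

\section{Removing a hyperbolic plane}

Whenever we compare ranks $n+2$ and $n$, the larger module is the orthogonal sum of the smaller one and a hyperbolic plane. From now on, $C_1$ is a sufficiently large integer constant.

\begin{prop}
\label{removal}
For $T\in\{Y,S\}$ and $C_1\le K\le n$,
\begin{multline*}
A_{n+2}(T^{K+1})=A_n(T^K,T_{x_1},\ldots,T_{x_d})\\
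+K(|T|-1)\tau+(|T|-d)\tau+(d-1)\tau_0+O(n^2q^{-cK}).
\end{multline*}
In particular, $D_{n+2}(K+1)=D_n(Y^K,Y_{x_1},\ldots,Y_{x_d})+O(n^2q^{-cK})$.
\end{prop}

\begin{proof}
In this proof $V$ has rank $n+2$, the point $e$ is a standard basis of the hyperbolic plane, $V'=e^\perp$, and $G'$ is the group of $V'$. A point $p$ is \emph{hyperbolic} if $Q(p)=Q(e)$. The group $G$ is transitive on hyperbolic points, and the stabilizer of $e$ is $G'$. The two families to be compared are
$$\cX=(w,TP,Tp)\quad\text{in }V,\qquad \cX'=(w,TP',(T_x\xi_x)_x)\quad\text{in }V',$$
where $P$ and $P'$ are tuples of $K$ random points. Let $\cE$ be the event that $p$ is hyperbolic and $\ip{xp}p=0$ for all $x$. Let $\cE'$ be the event that every $\xi_x$ is hyperbolic. These events are determined by $\cX$ and $\cX'$ respectively.

We first claim that the entropies of the conditioned laws satisfy
\begin{equation}
\label{conditioned}
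\begin{aligned}
H(\cX\mid\cE)&=H(\cX)-\tau_0-d\tau+O(n^2q^{-cK}),\\
H(\cX'\mid\cE')&=H(\cX')-d\tau_0+O(n^2q^{-cK}).
\end{aligned}
\end{equation}
Let $\iota=-\log\Pr(\cX)$. Then $0\le\iota=O(n^2)$ and $H(\cX\mid\cE)=\E[\iota\mid\cE]+\log\Pr[\cE]$. By Lemma~\ref{quadrics}, $\Pr[\cE\mid\rho]=q^{-\tau_0-d\tau}(1+O(q^{-cn}))$ for generic $\rho$.

For a $2K\times2$ matrix $M$ over $k$, the substitution $p\mapsto p+PM$ preserves the measure and permutes the values of $\cX$, so it preserves $\iota$. Therefore $\E[\iota1_{\cE}]=\E[\iota\theta]$, where $\theta$ is the average of $1_{\cE}$ over all these substitutions. If $M-M'$ is injective, then $p+PM$ and $p+PM'$ are independent random points, independent of $\rho$. This holds for all but a proportion $O(q^{1-2K})$ of pairs $(M,M')$. Thus $\theta/\Pr[\cE]$ has mean $1$ and variance $O(q^{-cK})$, which proves the first formula. The second follows in the same way, by shifting the $\xi_x$ independently.

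Next we claim that
\begin{equation}
\label{exact}
H(\cX\mid\cE)=H(\cX'\mid\cE')+\log[G:G']+K\tau.
\end{equation}
We work with the conditioned laws. Choose independent uniform $g_s\in G$ for $s\in T$. Let $\tilde\cX$ consist of the elements $g_s\rho(x)g_{sx}^{-1}$, one for each edge of $T$, together with all the $g_sP$ and $g_sp$. This is equivalent to knowing the elements attached to the edges of the spanning tree, together with the transform of $\cX$ by $g_{\langle w\rangle}$. The former are uniform and independent of the latter, and the law of $\cX$ is invariant under $G$. Hence
$$H(\tilde\cX)=H(\cX\mid\cE)+(|T|-1)\log|G|.$$
Define $\tilde\cX'$ similarly, using $G'$ and including $g_s\xi_x$ for $s\in T_x$. Its entropy is $H(\cX'\mid\cE')+(|T|-1)\log|G'|$.

The $g_sp$ are independent uniform hyperbolic points, with total entropy $|T|\log[G:G']$. By symmetry, in computing the remaining entropy of $\tilde\cX$ we may assume that they all equal $e$, and also that $p=e$. Then the $g_s$ are uniform in $G'$, and $\rho$ is uniform subject to $xe\in(V')^2$ for all $x$.

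For a hyperbolic point $\xi$ of $V'$, let $\sigma(\xi)$ send $e$ to $\xi$ and $\xi$ to $-e$, and fix their orthogonal complement. It lies in a root subgroup $\SL_2(q)$ of $G$. Put $\xi_x=xe$ and $\rho(x)=\sigma(\xi_x)\rho'(x)$. Then $\rho'\colon F\to G'$ and the hyperbolic points $\xi_x$ are uniform and independent. Write $P=P'+e\,t$, where the matrix $t$ has entropy $K\tau$. We have
$$g_s\rho(x)g_{sx}^{-1}=\sigma(g_s\xi_x)\cdot g_s\rho'(x)g_{sx}^{-1},\qquad g_sP=g_sP'+e\,t,$$
and the first of these elements sends $e$ to $g_s\xi_x$. So what remains of $\tilde\cX$ is equivalent to $(\tilde\cX',t)$. This proves (\ref{exact}).

Both families contain $(K+1)|T|$ marks, and $\log|V^2|=\log|(V')^2|+\tau$. The first assertion now follows from (\ref{conditioned}) and (\ref{exact}), and the second from Lemma~\ref{count}.
\end{proof}

\section{Edges and vertices}

Order $Y$ as in Lemma~\ref{stacking}. Let $s_0$ be the largest element of $Y_{x_1}$, and $e_0$ the edge from $s_0$ to $s_0x_1$.

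\begin{lem}
\label{matching}
Attach real numbers $\alpha_e$ to the edges and $\beta_s$ to the vertices of $Y$. Suppose that $\epsilon\ge0$, that $\alpha_{e_0}\le\epsilon$, and that $\alpha_e\le\beta_s+\epsilon$ whenever $e\ne e_0$ and $s$ is an end of $e$. Then
$$\sum_e\alpha_e\le(1-1/L)\sum_s\beta_s+L\epsilon.$$
\end{lem}

\begin{proof}
Removing $e_0$ leaves a path. Let $e_1$ be an edge of this path with $\alpha_{e_1}$ maximal. Match $e_1$ with both of its ends, and every other edge of the path with its end farther from $e_1$. Each vertex is used once, so
$$\sum_s\beta_s+L\epsilon\ge\alpha_{e_1}+\sum_{e\ne e_0}\alpha_e\ge\frac L{L-1}\sum_{e\ne e_0}\alpha_e.\qedhere$$
\end{proof}

\begin{prop}
\label{raw}
There is a constant $\beta<1$ such that for every $K$, the function $f(T)=\df(Tp\mid w,Sp_1,\ldots,Sp_K)$ satisfies $\sum_xf(S_x)\le\beta f(S)$.
\end{prop}

\begin{proof}
The increment $f(s\mid T)=f(T\cup\{s\})-f(T)$, for $s\notin T$, increases with $T$ and vanishes for $T=\emptyset$. Since $(\rho,xp)$ has the same law as $(\rho,p)$, we have $f(Tx)=f(T)$ for $T\subset S_x$. For the $x$-edge $e$ starting at $s$, put
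$$\alpha_e=f(s\mid\{s'\in Y_x:s'>s\}),$$
and put $\beta_s=f(s\mid\{s'\in Y:s'>s\})$. Lemma~\ref{matching} applies with $\epsilon=0$. Writing $g(T)=f(T)-\sum_xf(T_x)$, we obtain $f(Y)\le Lg(Y)$.

We pass from $Y$ to $S$ by adding one leaf at a time. Let $T=T'\cup\{v\}$, where $v$ is joined to $u\in T'$ by an $x$-edge. Let $T^u$ and $T^v$ be the sets of ends of the $x$-edges of $T'$ on the same side as $u$ and $v$ respectively. Then
$$f(T_x)-f(T'_x)=f(v\mid T^v)=f(u\mid T^u)\le f(T'),$$
and $g(T)-g(T')=f(v\mid T')-f(v\mid T^v)\ge0$. It follows that $f(T)\le2f(T')+g(T)$. By induction, $f(S)\le Cg(S)$.
\end{proof}

We need the same inequality for the excess. The plan is to reveal the relevant inner products before the marks. The next lemma shows that this does not cost the first mark its randomness. Put
$$\epsilon_n(B)=\frac{B^2(1+a_n(B))}n,\qquad \cP=(w,Yp_1,\ldots,Yp_K).$$

\begin{lem}
\label{hash}
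Let $K\ge1$ and $C_1K\le B\le n^{1/3}$. Let $W,Z$ be sets of words of length at most $5L$ such that $\langle w\rangle\gamma\notin Y$ for $\gamma\in W$, and $Z$ is disjoint from $\langle w\rangle\cup Z^{-1}$. For a further random point $p$, let
$$\Theta=\bigl((\ip p{\gamma p_b})_{\gamma\in W,\,b\le K},\ (\ip{\gamma p}p)_{\gamma\in Z}\bigr),\qquad t=\tau(K|W|+|Z|).$$
Then $H(\Theta\mid p,\cP)\ge t-O(\epsilon_n(B)+q^{-K})$.
\end{lem}

\begin{proof}
Let $P'$ be a tuple of $m=t+K$ more random points, and put $\cA=(\cP,P')$. Let $u$ consist of all marks in $Sp_1,\ldots,Sp_K,SP'$ which are not listed in $\cA$. Let $\cE$ be the event that $\rho(w)$ is generic and the conditional law of $u$ given $\cA$ has density at most $q^{c_0n/4}$ at $u$. Remove from $\cE$ those values of $\cA$ for which its conditional probability is below $1/2$. By (\ref{markov}) and (\ref{crude}), $\cE$ fails with probability $O((1+Ba_n(B))/n)$. It is independent of $p$.

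Condition on $\cA$ and $\cE$. Consider the component vectors of the points $\gamma p_b$ for $\gamma\in W$, and of $\gamma P'$ for $\gamma\in Z\cup Z^{-1}$. A non-trivial $k$-linear combination of these is a combination of the components of $u$ whose coefficients are Laurent polynomials in $\rho(w)$, not all zero. It therefore takes any given value with probability at most $2q^{c_0n/4-c_0n}\le q^{-c_0n/2}$.

Let $\rho,\tilde\rho$ be two independent samples from the conditional law, giving values $\Theta,\tilde\Theta$ at the same $p$. Then
$$\Pr[\Theta=\tilde\Theta]=q^{-t}\sum_\lambda\E\,\psi(\lambda(\Theta-\tilde\Theta)),$$
where $\lambda$ ranges over linear functionals. If $\lambda\ne0$ involves only the coordinates indexed by $W$, then $\lambda(\Theta-\tilde\Theta)$ is linear in $p$, and it is non-zero except with probability $q^{-c_0n/2}$.

Otherwise, as in Lemma~\ref{quadrics}, its polar rank is at least the rank of $\rho(a)-\tilde\rho(a)$ for some non-zero $a\in k[F]$, depending only on $\lambda$ and supported on $Z\cup Z^{-1}$. If that rank is less than $2m$, then $\rho(a)$ and $\tilde\rho(a)$ agree on a non-trivial $\F_q$-combination of the $2m$ vectors of $P'$. This has probability at most $q^{2m-c_0n/2}$. Hence
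$$\Pr[\Theta=\tilde\Theta]\le q^{-t}+q^{-m}+q^{2m-c_0n/2}\le q^{-t}(1+2q^{-K}).$$
By Jensen's inequality, the entropy of $\Theta$ given $p$ under this conditional law is at least $t-O(q^{-K})$. The failure of $\cE$ costs at most $t$ times its probability.
\end{proof}

\begin{prop}
\label{fine}
If $0\le K\le n^{1/3}$, then $\Delta_n(K)\ge-O(q^{-cn})$. If $K\ge1$ and $C_1K\le B\le n^{1/3}$, then
$$\sum_x\delta(Y_x\mid Y^K)\le(1-1/L)\Delta_n(K)+O(\epsilon_n(B)+q^{-K}).$$
\end{prop}

\begin{proof}
For $s\in Y$, let $\Lambda(s)=\{\gamma:s\gamma^{-1}\in Y\}$. Then $\mu(\gamma;T,Y)$ is the number of $s\in T$ with $\gamma\in\Lambda(s)$, and $\Lambda(sx)=\Lambda(s)x$ for $s\in Y_x$. A \emph{system of windows} for $T\subset Y$ is a choice of subsets $W(s)\subset\Lambda(s)$, $s\in T$, consisting of words of length at most $3L$, such that $\Lambda(s)\cap\Lambda(s')\subset W(s)$ for all distinct $s,s'\in T$.

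Two distinct vertices of $Y$ are joined by two arcs. Let $Z(T)$ be a set of representatives, modulo inversion, for the labels of the arcs joining distinct vertices of $T$. Given a system of windows, put
$$\Gamma_T(p)=\bigl(Q(p),\ (\ip{\gamma p}p)_{\gamma\in Z(T)},\ (\ip{\gamma p}{p_b})_{\gamma\in\bigcup W(s),\,b\le K}\bigr),$$
and let $t_T$ be the $\F_q$-dimension of the space in which it lies. It is a function of $\cP$ and $Tp$. By Lemmas~\ref{free} and~\ref{quadrics},
$$H(\Gamma_T(p)\mid\cP)=t_T-O(q^{-cn}).$$
For $s\in T$ define
\begin{align*}
t(s,T)&=\tau_0+2\tau\,|\{s'\in T:s'>s\}|+K\tau|W(s)|,\\
\alpha(s,T)&=N-t(s,T)-H\bigl(\gamma_sp\bigm|\cP,\ \Gamma_T(p),\ (\gamma_{s'}p)_{s'\in T,\,s'>s}\bigr).
\end{align*}
The data conditioned on here determine $Q(\gamma_sp)$. They also determine the inner products of $\gamma_sp$ with known points: two for each $s'>s$, and $K$ for each element of $W(s)$. These points are distinct translates of $p$ and the $p_b$, so they are independent except with probability $q^{-n/2}$. Lemma~\ref{quadrics} gives $\alpha(s,T)\ge-O(q^{-cn})$.

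By the definition of a system of windows and Lemma~\ref{stacking},
$$\sum_st(s,T)-t_T=\tau_0(|T|-1)+\frac\tau2\kappa'(T)+K\tau\kappa(T,Y).$$
The chain rule therefore yields
\begin{equation}
\label{chain}
\delta(T\mid Y^K)=\sum_{s\in T}\alpha(s,T)+O(q^{-cn}).
\end{equation}

We now choose windows. For $Y$, let $W(s_0)$ consist of the words of length at most $2L$ in $\Lambda(s_0)$. Define the other $W(s)$ by requiring $W(sx)=W(s)x$ along every edge except $e_0$. Each $W(s)$ contains the words of length at most $L$ in $\Lambda(s)$, so this is a system of windows by Lemma~\ref{stacking}. The first assertion follows from (\ref{chain}).

For $Y_x$ we use the same windows, except that for $Y_{x_1}$ the window at $s_0$ is $W(s_0)\cap W(s_0x_1)x_1^{-1}$. These are again systems of windows. If $\gamma$ labels an arc between distinct $s,s'\in Y_x$, then $x^{-1}\gamma x$ labels an arc between $sx$ and $s'x$, because the two endpoints move along distinct edges and never meet. Consequently $\Gamma_Y(p)$ determines both $\Gamma_{Y_x}(p)$ and $\Gamma_{Y_x}(xp)$.

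Let $\beta_s=\alpha(s,Y)$, and let $\alpha_e=\alpha(s,Y_x)$ for the $x$-edge $e$ starting at $s$. By (\ref{chain}), it remains to check the hypotheses of Lemma~\ref{matching} with $\epsilon=O(\epsilon_n(B)+q^{-K})$.

Suppose $e\ne e_0$. Let $\cD$ be the data conditioned on in $\alpha_e$. Let $u'$ be the tuple of marks $\gamma_{s'}p$ with $s'>s$ and $s'\notin Y_x$, and let $j$ be their number. The window at $s$ is the same for $Y$ and $Y_x$, so
$$\beta_s-\alpha_e=I\bigl(\gamma_sp\,;\,u',\Gamma_Y(p)\bigm|\cD\bigr)-2\tau j.$$
For each such $s'$, the two arcs between $s$ and $s'$ give two equations expressing matrices $\ip{w^i\gamma_sp}{\gamma_{s'}p}$, with different exponents $i$, in terms of $\Gamma_Y(p)$. By (\ref{crude}), the deficiencies of $\gamma_sp$ and $u'$ given $\cD$ are at most $Ba_n(B)+t_{Y_x}$, and $t_{Y_x}=O(K)$. Lemma~\ref{twosource} gives $\alpha_e\le\beta_s+O(\epsilon_n(B))$.

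We may equally compute $\alpha_e$ with $xp$ in place of $p$. The marks then become those of $p$ indexed by $Y_xx$, in the same order, and the window at $s$ becomes $W(s)x=W(sx)$. The same argument gives $\alpha_e\le\beta_{sx}+O(\epsilon_n(B))$.

Finally, take $T=Y_{x_1}$. The point $p^*=\gamma_{s_0}p$ is uniform and independent of $\rho$ and the $p_b$, so
$$\alpha_{e_0}=t_T-t(s_0,T)-H(\Gamma_T(p)\mid p^*,\cP)+O(q^{-cn}).$$
The number $t_T-t(s_0,T)$ counts coordinates of two kinds. The first are
$$\ip{\gamma p}{p_b}=\ip{p^*}{\gamma_{s_0}\gamma^{-1}p_b},$$
where $\gamma$ lies in some window but not in the window at $s_0$. Here $\gamma\notin\Lambda(s_0)$, that is, $s_0\gamma^{-1}\notin Y$. The second are
$$\ip{\gamma p}p=\ip{\gamma_{s_0}\gamma\gamma_{s_0}^{-1}p^*}{p^*},\qquad\gamma\in Z(T).$$
Here $0<|\gamma|<L$, so no conjugate of $\gamma$ lies in $\langle w\rangle$. Lemma~\ref{hash} gives the required bound for $\alpha_{e_0}$.
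\end{proof}

\section{The recursion}

\begin{prop}
\label{small}
For $K\le n^{1/5}$ we have $D_n(K)=O(\ln^{12}n)$.
\end{prop}

\begin{proof}
We use ranks $m\le n$ with $m\equiv n\pmod2$. We may assume $\beta\ge1-1/L$. Apply Proposition~\ref{removal} and expand by the chain rule. Each of the $d$ partial frames is then conditioned on $K$ whole frames and the preceding partial frames. Enlarge this to $K+d$ whole frames, using Lemma~\ref{monotone} in the case of the excess. Propositions~\ref{raw} and~\ref{fine} give
\begin{align}
A_{m+2}(K+1)&\le A_m(K)+\beta a_m(K+d)+O(K+m^2q^{-cK}),\label{recA}\\
D_{m+2}(K+1)&\le D_m(K)+\beta\Delta_m(K+d)+O(\epsilon_m(B)+m^2q^{-cK}).\label{recD}
\end{align}
The first holds for $C_1\le K\le m$. The second holds if, in addition, $C_1(K+d)\le B\le m^{1/3}$.

Fix an integer constant $M_0$ with $\beta(1-1/M_0)^{-d}<1$. Let $M$ be an integer with $M_0\le M\le n^{1/5}$, and put $K_0=\lceil\ln^2n\rceil$ and $B=3C_1MK_0$. For $B^3\le m\le n$, define
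\begin{align*}
E(m)&=\frac1M\sum_{j\ge0}\Bigl(1-\frac1M\Bigr)^j\Delta_m(K_0+j),&\Phi(m)&=D_m(K_0)+ME(m),\\
E'(m)&=\frac1{M_0}\sum_{j\ge0}\Bigl(1-\frac1{M_0}\Bigr)^ja_m(B+j),&\Phi'(m)&=A_m(B)+M_0E'(m).
\end{align*}
Both $A_m(K)$ and $D_m(K)$ are $O(m^2+K^2)$ for all $K$. So in sums with these weights, the terms with $j>MK_0$ contribute $O(n^{-10})$. The terms $m^2q^{-cK}$ with $K\ge K_0$, and the negative parts of the remaining $\Delta_m(K)$, are also $O(n^{-10})$. We suppress errors of this kind.

With the weights $M^{-1}(1-1/M)^j$, the averages of $D_m(K_0+j+1)$ and $D_m(K_0+j)$ are $\Phi(m)$ and $\Phi(m)-E(m)$. The average of $\Delta_m(K_0+j+d)$ is at most $(1-1/M)^{-d}E(m)$. The analogous statements hold for $A_m$, and $a_m(B)\le E'(m)$. Averaging (\ref{recD}) and (\ref{recA}) therefore gives
\begin{align*}
\Phi(m+2)&\le\Phi(m)-cE(m)+CB^2(1+E'(m))/m,\\
\Phi'(m+2)&\le\Phi'(m)-cE'(m)+CB.
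\end{align*}
Put $\Psi(m)=\Phi(m)+C_2B^2\Phi'(m)/m$, with $C_2$ a large constant. Since $\Phi'\ge0$,
\begin{equation}
\label{descent}
\Psi(m+2)\le\Psi(m)-c\Bigl(E(m)+\frac{B^2}mE'(m)\Bigr)+\frac{CB^3}m.
\end{equation}

First take $M=M_0$, so that $B=O(K_0)$. At the smallest admissible $m$ we have $\Psi(m)=O(m^2)=O(K_0^6)$. Summing (\ref{descent}) gives
\begin{equation}
\label{firstpass}
D_m(K_0)\le\Psi(m)=O(K_0^6+K_0^3\ln n)=O(K_0^6)\qquad(n/2\le m\le n).
\end{equation}

Now take $M=\lfloor n^{1/5}\rfloor$ and $n/2\le m\le n$. By (\ref{crude}), $\Phi'(m)\le A_m(0)+2BE'(m)$. Also $A_m(0)=D_m(0)\le D_m(K_0)$. With (\ref{firstpass}), this shows
$$\Psi(m)\le CK_0^6+CB\Bigl(E(m)+\frac{B^2}mE'(m)\Bigr).$$
So (\ref{descent}) implies
$$\Psi(m+2)\le(1-c/B)\Psi(m)+O(K_0^6/B+B^3/n).$$
Iterating from $m\approx n/2$, where $\Psi=O(n^2)$, we obtain
$$\Psi(n)=O(K_0^6+B^4/n)=O(K_0^6).$$
As $(1-1/M)^j\ge1/4$ for $j\le M$, we conclude that for $K\le M$,
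$$D_n(K)\le D_n(K_0+M)\le4\Phi(n)\le4\Psi(n).\qedhere$$
\end{proof}

\section{Proof of Theorems~\ref{main} and~\ref{family}}

We use two facts about characters. By \cite[Theorem~A]{LT}, there is an absolute constant $c>0$ such that for every finite quasisimple group $G$ of Lie type, every irreducible character $\chi$, and every $b\in G$,
$$|\chi(b)|\le\chi(1)^{1-c\log|b^G|/\log|G|}.$$
By \cite{LaSe}, the non-trivial irreducible characters of our groups have degree at least $q^{cn}$. Since $|G|\le q^{n^2}$, it follows that
\begin{equation}
\label{ratio}
|b^G|\ge q^{rn/2},\quad\chi\ne1\quad\Longrightarrow\quad|\chi(b)|/\chi(1)\le q^{-cr}.
\end{equation}

\begin{prop}
\label{mixing}
For $C_1\le K\le n^{1/3}$,
$$\Vert w_*U_{G^d}-U_G\Vert\le C\,\frac{D_n(K)+\log2}K+Cq^{-cK}.$$
\end{prop}

\begin{proof}
It suffices to bound $|\E\phi(\rho(w))|$, where $\phi$ is a real class function of mean zero with $|\phi|\le1$.

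Let $P=(p_1,\ldots,p_K)\in V^{2K}$ and $u_i=y_i\cdots y_1$. The vertices of $Y$ are the cosets of the $u_i^{-1}$ for $0\le i<L$. So $(w,YP)$ is equivalent to $(g,m)$, where $g=\rho(w)$ and $m=(m_i)$ with $m_i=u_i^{-1}P$. We compare its law with the uniform measure $\nu$ on $G\times(V^{2K})^L$. On this space define
$$\Gamma(g,m)=\bigl((Q(m_i))_i,\ (\ip{m_i}{m_j},\ip{gm_j}{m_i})_{i<j}\bigr),$$
with values in a space of dimension $t=O(K^2)$. For generic $g$, Lemma~\ref{quadrics} applies to $m\mapsto\Gamma(g,m)$. Hence each value of $\Gamma$ has $\nu$-probability $q^{-t}(1+O(q^{-cn}))$, and given any such value, $g$ is within $O(q^{-cn})$ of uniform.

Under the true law, the identities of \S3 confine $\Gamma$ to a set of at most $q^{t-\kappa[Y^K]}$ values. The mean relative entropy of the true law given $\Gamma$, with respect to $\nu(\,\cdot\mid\Gamma)$, is therefore
$$\log|G|+KLN-t-H(g,m)+H(\Gamma)+O(q^{-cn})\le D_n(K)+O(q^{-cn}).$$
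Consequently, if $\nu(\cE\mid\Gamma)\le q^{-s}$ for every value of $\Gamma$, then
\begin{equation}
\label{transfer}
\Pr[\cE]\le\bigl(D_n(K)+\log2+O(q^{-cn})\bigr)/s.
\end{equation}

Let $r=\lfloor K/5\rfloor$. Call $Q\in\cQ_{2K}$ \emph{good} if $(k^{2K},Q)$ contains an orthogonal sum of $2r$ hyperbolic planes. For a uniform element of $\cQ_{2K}$, the radical of the associated pairing has expected size $O(q)$. Thus, by Lemma~\ref{quadrics}, $Q(P)$ is good except with probability $O(q^{-cK})$.

For each good $Q$, fix such an orthogonal sum $V_0$, and two complementary totally singular submodules of $V_0$ with dual bases. Let $\mathsf H\cong\F_{q^r}$ be the group of matrices $\left(\begin{smallmatrix}1&a\\0&1\end{smallmatrix}\right)$, with $a\in\F_{q^r}\subset M_r(\F_q)$, acting on the first submodule and contragrediently on the second. If $Q(v)=Q$ and $h\in\mathsf H$, let $b(v,h)\in G$ act as $h$ on $vV_0$ and trivially on its orthogonal complement. We have
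\begin{equation}
\label{lowrank}
b(v,h)z=z+vM_h\ip zv
\end{equation}
for a matrix $M_h$ depending only on $Q$ and $h$. If $h\ne1$, the image of $b(v,h)-1$ is a free module of rank $2r$. Its $G$-orbit has at least $q^{rn/2}$ elements, by the orbit estimate in Lemma~\ref{free}. So (\ref{ratio}) applies to $b(v,h)$.

Let $J$ be the set of $j\in[0,L-1]$ such that either $y_{j+1}=x_1$, in which case we put $\eta_j=1$, or $j\ge1$ and $y_j=x_1^{-1}$, in which case we put $\eta_j=-1$. Note that $0\in J$. When all $Q(m_i)$ equal a good $Q$, define
$$g_h=g\prod_{j\in J}b(m_j,h^{\eta_j}),\qquad\bar\phi(g,m)=\frac1{|\mathsf H|}\sum_{h\in\mathsf H}\phi(g_h),$$
where the indices in the product decrease from left to right. Given $P$, replacing $\rho(x_1)$ by $\rho(x_1)b(P,h)$ preserves the law of $\rho$ and replaces $g$ by $g_h$. Thus $\phi(g)$ and $\bar\phi(g,m)$ have the same expectation on the event that $Q(P)$ is good. By (\ref{transfer}) and Chebyshev's inequality, it is enough to show
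\begin{equation}
\label{second}
\E_\nu[\bar\phi^2\mid\Gamma]=O(q^{-cK})
\end{equation}
for each value of $\Gamma$ in which all $Q(m_i)$ equal a good $Q$.

We can realize $\nu$ by choosing independent uniform $a_1,\ldots,a_L\in G$ and $v_0,\ldots,v_{L-1}\in V^{2K}$, and setting $g=a_L\cdots a_1$ and $m_i=(a_i\cdots a_1)^{-1}v_i$. Then $\Gamma$ records the $Q(v_i)$ and the matrices $\ip{a_j\cdots a_{i+1}v_i}{v_j}$ for $0<j-i<L$, with indices modulo $L$. For $J'\subset J$, the substitutions
$$a_{j+1}\mapsto a_{j+1}b(v_j,h^{\eta_j})\qquad(j\in J')$$
define an action of $\mathsf H$. By (\ref{lowrank}), the new value of $\Gamma$ is a function of the old one, so this action permutes the fibers of $\Gamma$. Taking $J'=J$, we see that the mean of $\phi(g_h)\phi(g_{h'})$ on one fiber is the mean of $\phi(g_{h(h')^{-1}})\phi(g)$ on another. So (\ref{second}) will follow once we prove
\begin{equation}
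\label{correlation}
\E_\nu[\phi(g_h)\phi(g)\mid\Gamma]=O(q^{-cK})\qquad(h\ne1).
\end{equation}
Write $g_h=g^*b(m_0,h)$. Taking $J'=J\setminus\{0\}$, we see that given $\Gamma$, the element $g^*$ is within $O(q^{-cn})$ of uniform.

Given $\Gamma$, $g$, and the $m_j$ with $j\ge1$, the tuple $m_0$ is uniform subject to $Q(m_0)=Q$ and a prescribed value of $\ip{m_0}z$, where $z=(m_j,gm_j)_{j\ge1}$. We show that the linear condition can be ignored. Define functions on $V^{2K}$ by
$$f_0(v)=1_{Q(v)=Q},\qquad f_1(v)=f_0(v)\,\phi(g^*b(v,h)),$$
and identify $V^{2K}$ with its dual. By Parseval's identity, only $O(q^{c_0n/2})$ frequencies have $|\hat f_0|$ or $|\hat f_1|$ greater than $q^{-c_0n/4}$. Call a vector \emph{bad} if it is zero or a component of such a frequency. The set of bad vectors depends only on $g^*$.

The tuple $z$ has the same span as $z^*=(m_j,g^*m_j)_{j\ge1}$. If $g^*$ is generic and the $m_j$ are uniform, each of the $q^{O(K)}$ non-trivial combinations of $z^*$ takes a given value with probability at most $q^{-c_0n}$. For fixed $m$, the map $g\mapsto g^*$ preserves $U_G$, and conditioning on $\Gamma$ multiplies probabilities by at most $q^{O(K^2)}$. Hence, except with conditional probability $O(q^{-cn})$, no non-trivial combination of $z^*$ is bad. The same is then true of $z$.

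In this case, expand the indicator of the linear condition in characters. Each of the $q^{O(K^2)}$ non-trivial characters meets a small Fourier coefficient, while $\hat f_0(0)\ge q^{-O(K^2)}$. So the conditional mean of $\phi(g_h)$ is
$$\hat f_1(0)/\hat f_0(0)+O(q^{-cn})=\phi_h(g^*)+O(q^{-cn}),$$
where $\phi_h(a)$ is the mean of $\phi(a\,b(v,h))$ over all $v$ with $Q(v)=Q$. The law of $b(v,h)$ is invariant under conjugation, so (\ref{ratio}) gives $\Vert\phi_h\Vert_{L^2(U_G)}\le q^{-cr}$. The left side of (\ref{correlation}) is thus bounded in absolute value by
$$\E_\nu\bigl[|\phi_h(g^*)|\bigm|\Gamma\bigr]+O(q^{-cn})\le q^{-cr}+O(q^{-cn}).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that $n$ is large. Take $K=\lfloor n^{1/5}\rfloor$ in Propositions~\ref{small} and~\ref{mixing}. The distance is $O(n^{-1/5}\ln^{12}n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{family}]
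Every finite simple group of Lie type of rank greater than $8$ is a quotient of one of the groups in Theorem~\ref{main}. By that theorem, it is enough to fix a type and a large $n$, and to show that the distance tends to $0$ as $q\to\infty$. Let $M=\lfloor n^{1/5}\rfloor$. Passing to a subsequence, we may assume that $D_n(K)$ has a limit $D(K)$ for each $K\le M$.

The family $(w,Yp_1,\ldots,Yp_K)$ is the image of a uniform $\F_q$-point of a geometrically irreducible variety under a morphism, both of bounded complexity. (In the orthogonal case, we lift $\rho$ to the spin group.) By the Lang--Weil estimates, its entropy is the dimension of the image of that morphism plus $o(1)$. Hence each $D(K)$ is an integer. As word maps are dominant \cite{Bor}, $D(0)=0$.

The increments of $D$ are non-negative by Proposition~\ref{fine}. They are non-decreasing by Lemma~\ref{monotone}, because the error term there is $O(M^2/n)<1$. If $D(C_1)\ne0$, it follows that $D(M)\ge M-C_1$, contrary to Proposition~\ref{small}. So $D(C_1)=0$. Since $\log2=\log_q2\to0$, Proposition~\ref{mixing} with $K=C_1$ completes the proof.
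\end{proof}

By \cite[Theorem~2]{LST}, it follows that $w$ has geometrically irreducible generic fiber on every simple, simply connected algebraic group of sufficiently large rank over a finite field.

\section{Questions}

The method needs $n$ to be large compared with the length of $w$. In particular, it says nothing about the following case.

\begin{question}
Is every non-power word almost uniform for the groups $\mathrm{PSL}_2(q)$?
\end{question}

We have not tried to optimize the exponent in Theorem~\ref{main}, and a power of $n$ is unlikely to be the true rate.

\begin{question}
Is the distance in Theorem~\ref{main} at most $q^{-c(w)n}$ for all large $n$?
\end{question}

Frames can be defined for any finitely generated subgroup of $F$, but the choice of windows in Proposition~\ref{fine} uses the fact that $Y$ is a cycle.

\begin{question}
Suppose $w_1,\ldots,w_e$ freely generate a subgroup of $F$, and every strictly larger subgroup has rank greater than $e$. Does the law of $(w_1,\ldots,w_e)$ approach $U_{G^e}$ in $L^1$ for classical groups $G$ of growing rank?
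\end{question}

\end{document}
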